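\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}

\title[The least order of the lattice point remainder]
{The least possible order of the lattice point remainder of a smooth convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11P21; Secondary 11K38, 42B20}

\begin{document}

\begin{abstract}
We determine how small the lattice point remainder of a dilated smooth
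convex body of positive curvature can be, when both the body and the centre
of dilation may be chosen. In odd dimension $d$ the answer is
$R^{(d-1)/2}$, with no $\eps$ and no logarithm. In even dimension it is
$R^{(d-1)/2}\log\log R$. The bodies attaining these orders are dense among
the symmetric ones, and for each of them almost every centre will do.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$. By a \emph{smooth body} we mean a compact convex set
$K\subset\R^d$, with $0$ in its interior, whose boundary is $C^\infty$ and has
positive Gauss curvature. For $R>0$ and $\al\in\R^d/\Z^d$ put
\[
P(R,\al)=\#\{n\in\Z^d: n+\al\in RK\}-R^d\vol K,\qquad s=\frac{d-1}2 .
\]
The history of this remainder is surveyed in \cite{IKKN}. For $\al=0$,
Jarn\'\i k ($d=2$) and Hlawka \cite{Hl} proved that $P=\Omega(R^s)$, and Nowak
improved this to $\Omega(R^s(\log R)^{(d-1)/2d})$; see \cite[\S3]{IKKN}.
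Nowak's argument depends on the centre being a lattice point. For a disc,
$R^{-1/2}P$ is unbounded whatever the centre \cite{BCDL}. On the other hand,
Kendall \cite{Ke} showed that for each $R$ the root mean square of $P$ over
$\al$ is $O(R^s)$. There are $L^p$ versions of this in \cite{BCGT,CGG}, and
results on averages over random metrics in \cite{HIW,PT}.

Upper bounds valid for all $R$ are much weaker. In the plane
$O(R^{1/2+\eps})$ is conjectured for every smooth body, while the known
exponents, such as Huxley's \cite{Hu}, exceed $0.62$. For $d\ge3$ see
\cite{Mu,Gu}. Jarn\'\i k obtained $O(R^{d/2+\eps})$ for almost all
ellipsoids with fixed axes (see \cite{ISS}). We know of no published
example of a smooth body and a centre for which even $O(R^{s+\eps})$ has
been proved.

We consider two questions. (i) Is the lower bound $R^s$ attained by some
smooth body and some centre? (ii) If not, what is the least order that
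occurs? The answers depend on the parity of $d$. Put
\[
L(R)=\begin{cases}1,& d\text{ odd},\\ \log\log(R+16),& d\text{ even}.\end{cases}
\]
We show that $P(R,\al)=\Omega(R^sL(R))$ for every smooth body and every $\al$
(Theorem \ref{lower}), and that there are smooth bodies with
$P(R,\al)=O(R^sL(R))$ for almost every $\al$ (Theorem \ref{upper}). For
example, there is a smooth body in $\R^3$ whose dilates about a suitable
point contain $R^3\vol K+O(R)$ lattice points. Our bodies are specially
constructed, and we obtain no upper bound for the ball or any other
prescribed body.

The function $R^{-s}P$ behaves like an almost periodic function of $R$
whose frequencies are the values of the support function of $K$ on $\Z^d$.
If these are linearly independent, the terms can be made to reinforce one
another. We go to the other extreme and make them rational, with
denominators that grow quickly but not too quickly. A large radius then
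either scatters a block of terms or reproduces its value at a small radius,
which may be negative. In odd dimension negative radii behave like positive
ones. In even dimension they carry logarithmic singularities, and these
account for the factor $\log\log R$.

The following notation is used throughout.
\begin{align*}
e(x)&=e^{2\pi ix},\qquad \hat f(\xi)=\textstyle\int f(x)e(-x\cdot\xi)\,dx,
 \qquad \sigma=s+1,\qquad \phi=\pi(d+1)/4,\\
H(\xi)&=\max\{x\cdot\xi:x\in K\},\qquad \|\al\|=\dist(\al,\Z^d),\\
\kappa(\xi)&=\text{the Gauss curvature of $\partial K$ where the outer normal is }\xi/|\xi|.
\end{align*}
A \emph{dyadic} number is one of $1,2,4,\dots$. We fix a smooth nonincreasing
function $\chi$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$, and put $\psi(x)=\chi(x)-\chi(2x)$. The estimates of Sections 1
and 2 involve only a number of derivatives of $H$ depending on $d$. They are
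therefore uniform over any family in which these derivatives are bounded on
the unit sphere, and in which $H$ and the radii of curvature are bounded below
there. We call such a family \emph{controlled}.

Our starting point is the classical stationary phase expansion
(\cite{Hl}, \cite[\S7.7]{Ho}).

\begin{lemma}\label{expansion}
There are smooth functions $a_l$, homogeneous of degree $0$, with
$a_0=\pi^{-1}e^{-i\phi}\kappa^{-1/2}$, such that for $\xi\ne0$
\[
\widehat{1_K}(\xi)=\frac12\sum_{l=0}^d|\xi|^{-\sigma-l}
\Bigl(\overline{a_l(\xi)}\,e(-H(\xi))+a_l(-\xi)\,e(H(-\xi))\Bigr)
+O(|\xi|^{-\sigma-d-1}).
\]
\end{lemma}

\begin{corollary}\label{series}
Let $t>0$ and let $v$ be a bounded, real, even function on $\Z^d$. Then
\begin{multline*}
\sum_{m\ne0}v(m)\,t^\sigma\widehat{1_K}(tm)e(m\cdot\al)
=\Re\sum_{l=0}^dt^{-l}\sum_{m\ne0}\frac{v(m)a_l(m)}{|m|^{\sigma+l}}
e(tH(m)-m\cdot\al)\\
+O\Bigl(t^{-d-1}\sum_{m\ne0}|v(m)||m|^{-\sigma-d-1}\Bigr),
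\end{multline*}
the series converging in $L^2(d\al)$. For $v=1$ the left side is the Fourier
series of $t^{-s}P(t,\al)$.
\end{corollary}

\section{Dyadic blocks and lattice points near the boundary}

Let $J$ be a large integer depending only on $d$. An \emph{amplitude} is a
function $a$ supported in $\frac14\le|\xi|\le4$ with $\|a\|_{C^J}\le1$.
For real $t$ and dyadic $M$ put
\[
S_M(t,\al;a)=M^{-\sigma}\sum_m a(m/M)e(tH(m)-m\cdot\al),\qquad
S_M^*(t,\al)=\sup_a|S_M(t,\al;a)|.
\]
For real $M>0$ put
\[
F_M(t,\al)=\Re\sum_{m\ne0}\psi(|m|/M)|m|^{-\sigma}a_0(m)e(tH(m)-m\cdot\al),
\]
and let $F_{M_1,M_2}$ be the sum of the $F_M$ with $M=2^jM_1\le M_2$, $j\ge0$.
Trivially $S_M^*,F_M\ll M^s$. Also $F_M\ll S^*_{M'}$ if $M'$ is dyadic and
$M'\le M<2M'$.

\begin{lemma}\label{kernel}
Let $a$ be an amplitude, $M\ge1$, and
$\Phi(x)=M^{-\sigma}\int a(\xi/M)e(tH(\xi)-x\cdot\xi)\,d\xi$. Then
\[
\Phi(x)\ll\begin{cases}
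M^s(1+M|x|)^{-d-2},&|t|M\le1,\\
|t|^{-s}\bigl(1+M\dist(x,\partial(tK))\bigr)^{-d-2},&|t|M\ge1.
\end{cases}
\]
\end{lemma}

\begin{proof}
This is the usual bound for a wave kernel. The first case follows by
integration by parts. In the second, put $\lambda=tM$, $y=x/t$ and
$\Delta=\dist(y,\partial K)$, so that
\[
\Phi(x)=M^s\int a(\eta)e\bigl(\lambda(H(\eta)-y\cdot\eta)\bigr)\,d\eta .
\]
Since $\nabla H$ takes its values in $\partial K$, integration by parts
suffices unless $\Delta$ is small. In that case write $\eta=r\theta$ with
$|\theta|=1$. The function $H(\theta)-y\cdot\theta$ has a nondegenerate
minimum, equal to $\pm\Delta$, and is $\gg1$ outside a small neighbourhood of
the minimum point. Outside this neighbourhood we integrate by parts in $r$.
Inside it, stationary phase in $\theta$ gives
$|\lambda|^{-s}\int b(r)e(\pm\lambda\Delta r)\,dr$, where $b$ has compact
support and $d+2$ bounded derivatives. We integrate by parts again.
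\end{proof}

For $t>0$ define
\[
W(t,M,\al)=\sum_{n\in\Z^d}\bigl(1+M\dist(n+\al,\partial(tK))\bigr)^{-d-2}.
\]

\begin{lemma}\label{tail}
Suppose that $t>0$, $M_1\ge1$ and $tM_1\ge1$. For $M_2\ge M_1$ and dyadic
$M\ge M_1$,
\[
S^*_M(t,\al)+|F_{M_1,M_2}(t,\al)|\ll t^{-s}\bigl(1+W(t,M_1,\al)\bigr).
\]
\end{lemma}

\begin{proof}
By Poisson summation $S_M=\sum_n\Phi(n+\al)$, which gives the bound for
$S_M^*$. For the other term we may assume $M_2/M_1$ is a power of $2$. Apply
Corollary \ref{series} with $v(m)=\chi(|m|/M_2)-\chi(2|m|/M_1)$. The term
$l=0$ is $F_{M_1,M_2}$. The terms $l\ge1$ are
$\ll\sum_{M\gg M_1}(tM)^{-1}t^{-s}W(t,M_1,\al)$, and the error term is
$\ll t^{-s}$. The left side equals
\[
t^{-s}\sum_n\bigl(1_{tK}*k_{M_2}-1_{tK}*k_{M_1/2}\bigr)(n+\al),
\qquad\text{where }\ \hat k_M(\xi)=\chi(|\xi|/M).
\]
Since $|1_{tK}*k_M(x)-1_{tK}(x)|\ll(1+M\dist(x,\partial(tK)))^{-d-2}$, the
lemma follows.
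\end{proof}

In the rest of this section $K=-K$. Replacing $m$ by $-m$, we find that
$S_M^*(-t,\al)=S_M^*(t,\al)$ and
\[
F_M(t,\al)=\frac1\pi\sum_{m\ne0}\frac{\psi(|m|/M)}{|m|^\sigma\kappa(m)^{1/2}}
\cos(2\pi tH(m)-\phi)\cos(2\pi m\cdot\al).
\]
If $d$ is odd, then $\phi$ is a multiple of $\pi/2$, and hence
\begin{equation}\label{parity}
F_M(-t,\al)=(-1)^{(d+1)/2}F_M(t,\al).
\end{equation}
This is the only place where the parity of $d$ enters the upper bound.

For $M_0\ge0$, let $D(t,M_0,\al)$ be the supremum of the following quantities:
\begin{itemize}
\item $|F_M(t,\al)|$ for $M\ge M_0$, and $S_M^*(t,\al)$ for dyadic $M\ge M_0$;
\item $|F_{M_1,M_2}(t,\al)|$ for $M_2\ge M_1\ge M_0$, provided that $t\ge0$
or $d$ is odd.
\end{itemize}
The trivial bound gives
\begin{equation}\label{trivial}
D(t,0,\al)\le D(t,M_0,\al)+O(M_0^s)\qquad(M_0\ge1).
\end{equation}

\begin{lemma}\label{small}
If $|t|\le1$, then $D(t,0,\al)\ll\|\al\|^{-s}$.
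\end{lemma}

\begin{proof}
By symmetry we may take $t\ge0$. Suppose that $t\le c\|\al\|$, with $c$ small.
Then Lemma \ref{kernel} gives $S_M^*\ll M^s(1+M\|\al\|)^{-d-2}$, and the sum of
this over dyadic $M$ is $\ll\|\al\|^{-s}$. Otherwise, \eqref{trivial} with
$M_0=1/t$ and Lemma \ref{tail} give $D\ll t^{-s}$, because $W\ll1$ for $t\le1$.
\end{proof}

\begin{remark}\label{device}
Later $K$ will be random, and so will the amplitudes that come from the
$a_l$. Expanding in a Fourier series on a large cube, we can write any
amplitude as $\sum_\nu c_\nu\tilde a_\nu$ with
$|c_\nu|\ll(1+|\nu|)^{-J}$. Here the $\tilde a_\nu$ are fixed functions,
supported in $\frac18\le|\xi|\le8$, with
$\|\tilde a_\nu\|_{C^{J-d-1}}\ll(1+|\nu|)^{J-d-1}$. So, to bound the
expectation of a supremum over all amplitudes, it is enough to treat one
nonrandom function $a$ supported in the larger annulus, using only its
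$C^{J-d-1}$ norm.
\end{remark}

\section{Lower bounds for every body}

\begin{theorem}\label{lower}
For every smooth body and every $\al$ we have $P(R,\al)=\Omega_\pm(R^s)$.
If $d$ is even, then
\[
\limsup_{R\to\infty}\frac{(-1)^{d/2}P(R,\al)}{R^s\log\log R}>0 .
\]
\end{theorem}

As in Littlewood's theorem on primes \cite{Li}, we use Dirichlet's theorem
to move a logarithmic singularity to large values of the variable. Here
the singularity is at a negative radius.

\begin{proof}
Constants may depend on $K$ and $\al$. Choose $t_0<0$ so that
$\partial(t_0K)$ contains $N_0\ge1$ points of $\Z^d+\al$. Let $k\ge0$ be an
even Schwartz function on $\R$ with $\hat k(0)=1$ and $\hat k$ supported in
$[-1,1]$. Put
\[
\Lambda_M(t)=\sum_{m\ne0}\hat k(H(m)/M)|m|^{-\sigma}\kappa(m)^{-1/2}
e(tH(m)-m\cdot\al).
\]
We claim that
\begin{equation}\label{logsing}
\Lambda_M(t_0)=N_0|t_0|^{-s}e^{-\pi i(d-1)/4}\log M+O(1).
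\end{equation}

Insert the factors $\psi(H(m)/M')$, where $M'\le2M$ runs over powers of $2$,
and apply Poisson summation to each piece. By Lemma \ref{kernel}, with a
different annulus, the points of $\Z^d+\al$ not on $\partial(t_0K)$
contribute $O(1/M')$. Now consider a point $t_0y$, where $y\in\partial K$ has
outer normal $\theta_0$. In polar coordinates the phase is $rt_0h(\theta)$,
with $h(\theta)=H(\theta)-y\cdot\theta$. The function $h$ is positive except at
$\theta_0$, where it vanishes and has Hessian determinant
$1/\kappa(\theta_0)$. Integrate by parts in $r$ away from $\theta_0$, and use
stationary phase in $\theta$ near $\theta_0$. As $t_0<0$ and
$d-1-\sigma-s=-1$, this point contributes
\[
|t_0|^{-s}e^{-\pi i(d-1)/4}\int_0^\infty\psi(r/M')\hat k(r/M)\frac{dr}r+O(1/M').
\]
Summing over $M'$ gives \eqref{logsing}.

Let $g(u)=Mk(Mu)\chi(|u|)$. Then $g\ge0$, $\int g\le1$, and for every $A$
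\[
\hat g(v)=\hat k(v/M)+O_A\bigl(M^{-A}(1+|v|)^{-A}\bigr).
\]
For $R_0\ge4$ the function $x\mapsto\int1_{RK}(x)R^{-s}g(R-R_0)\,dR$ is smooth
and has compact support. Poisson summation and Lemma \ref{expansion}
therefore give
\begin{equation}\label{average}
\int R^{-s}P(R,\al)g(R-R_0)\,dR
=\frac1\pi\Re\bigl(e^{-i\phi}\Lambda_M(R_0)\bigr)+O\bigl(M^sR_0^{-1}+M^{-d-1}\bigr).
\end{equation}

Fix a large $M$. By \eqref{logsing}, $\Lambda_M$ is a trigonometric
polynomial with positive frequencies having a coefficient of modulus
$\gg M^{-d}$. A real trigonometric polynomial without constant term has
supremum at least half its largest coefficient (see, for example,
\cite[Lemma 2.1]{FK}). By almost periodicity, the main term of \eqref{average}
is $\gg M^{-d}$ for arbitrarily large $R_0$, and so is its negative. This
proves the first assertion.

Now let $d$ be even and let $M\to\infty$ through integers. By Dirichlet's
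theorem there is a multiple $\tau$ of $M^d$, with
$M^d\le\tau\le\exp(O(M^d\log M))$, such that $\tau H(m)$ is within $M^{-d}$
of an integer whenever $H(m)\le M$. Take $R_0=\tau+t_0$. Then
$\Lambda_M(R_0)=\Lambda_M(t_0)+O(1)$. Since
$e^{-i\phi}e^{-\pi i(d-1)/4}=(-1)^{d/2}$, the right side of \eqref{average} is
\[
(-1)^{d/2}\pi^{-1}N_0|t_0|^{-s}\log M+O(1).
\]
As $\log M\gg\log\log R_0$ and $g$ is supported in $[-2,2]$, the second
assertion follows.
\end{proof}

\section{Bodies with the least remainder}

\begin{theorem}\label{upper}
Every $C^\infty$ neighbourhood of a smooth body $K_0=-K_0$ contains a smooth
body $K=-K$ such that
\[
\int_{\R^d/\Z^d}\ \sup_{R\ge1}\frac{|P(R,\al)|}{R^sL(R)}\,d\al<\infty .
\]
\end{theorem}

\begin{corollary}
For such a body and almost every $\al$,
\[
0<\limsup_{R\to\infty}\frac{|P(R,\al)|}{R^sL(R)}<\infty .
\]
No smooth body and centre have a remainder of smaller order. In particular,
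$P(R,\al)=O(R^{(d-1)/2})$ is possible if and only if $d$ is odd.
\end{corollary}

The corollary is immediate from Theorems \ref{lower} and \ref{upper}. By
Nowak's theorem, the centre $\al=0$ is always exceptional.

We construct $K$ at random. Let $H_0$ be the support function of $K_0$, and let
$\omega_0$ and $i_0$ be large integers. Let $(\omega_i)$ be a nondecreasing
sequence of integers tending to infinity, with
$\omega_0\le\omega_i\le\omega_0+i$. It will be specified later. Put
\[
Q_i=2^{\lfloor2^{i/2}\rfloor},\qquad
\mathcal P_i=\{m\in\Z^d\text{ primitive}:2^i\le|m|<2^{i+1}\},
\]
and note that $Q_i\mid Q_{i+1}$. We shall take
\[
H=H_0+\sum_{i\ge i_0}(A_i+U_i+V_i),
\]
where each term is even and homogeneous of degree $1$. The random variables
introduced in (a), (b) and (c) are all independent.

\smallskip
(a) \emph{Polynomial perturbations.} Single out one of the $d$ coordinates,
call it $q$, and write $\xi=q(x,1)$ with $x\in\R^{d-1}$. A \emph{chart} at stage
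$i$ is a cube $C$ in $x$-space, of side $4^{-i-1}$, which meets $[-3,3]^{d-1}$
and has its centre in $4^{-i-2}\Z^{d-1}$. The concentric double $2C$ contains
at most one point $x$ that comes from a lattice vector of length less than
$2^i$. Let $x_C$ be this point if it exists, and the centre of $C$ otherwise.
Let $\theta_C$ be a rescaled copy of a fixed smooth cutoff, equal to $1$ on $C$
and supported in $2C$. Define
\[
A_i(\xi)=2^{-i^2}\sum_C|q|\,\theta_C(x)\sum_{1\le|\gamma|\le i}g_{C,\gamma}(x-x_C)^\gamma ,
\]
summed over the charts for all $d$ choices of $q$. The $g_{C,\gamma}$ have a
fixed smooth density of compact support. Thus $A_i(m)=0$ for all lattice
vectors with $|m|<2^i$.

\smallskip
(b) \emph{Perturbations of single rays.} For each pair $\pm m\in\mathcal P_i$ let
$\beta_m$ be an even smooth bump, homogeneous of degree $1$, with
$\beta_m(m)=1$. We take it supported within an angle $c4^{-i}$ of $\pm m$, where
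$c$ is small. These bumps have disjoint supports, and $\beta_m$ vanishes at
all other primitive vectors of length less than $2^{i+1}$. Put
\[
U_i=2^{-i\omega_i}\sum_{\pm m\in\mathcal P_i}u_m\beta_m,
\]
with $u_m$ uniform on $[0,1]$.

\smallskip
(c) \emph{Levels.} Each pair $\pm m\in\mathcal P_i$ receives a level
$\iota(m)\in\{i,i+1\}$, which equals $j$ with probability $\psi(|m|/2^j)$.

\smallskip
(d) \emph{Rounding.} Successively for $i=i_0,i_0+1,\dots$, put
$V_i=\sum_{\pm m\in\mathcal P_i}r_m\beta_m$. Here $r_m$ is the number in
$(-1/Q_{\iota(m)},0]$ that makes the value at $m$ of
\[
H_0+\sum_{l\le i}(A_l+U_l)+\sum_{l<i}V_l+V_i
\]
a multiple of $1/Q_{\iota(m)}$.

\smallskip
All later terms vanish on $\mathcal P_i$. Hence
\begin{equation}\label{rational}
Q_{\iota(m)}H(m)\in\Z\qquad(m\in\mathcal P_i,\ i\ge i_0).
\end{equation}
Also $V_i(\xi)\ll|\xi|/Q_i$, and $V_i$ depends only on the random variables
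of stages up to $i$.

On the unit sphere, the $C^r$ norm of $A_i+U_i+V_i$ is at most
$2^{O_r(i)}(2^{-i^2}+2^{-i\omega_i}+Q_i^{-1})$, and the same holds for each
of the three terms. So $H$ is $C^\infty$. We fix $\omega_0$, and then $i_0$, so
large that $H$ is always the support function of a smooth body in the given
neighbourhood and in a fixed controlled family. We require this for every
choice of $(\omega_i)$, and also when any of the $V_i$ are omitted. From now
on, implied constants may depend on $K_0$, $\omega_0$ and $i_0$, but not on
the sequence $(\omega_i)$. The symbol $\E$ denotes expectation over $K$ and
over an independent, uniformly distributed $\al$.

The terms $A_i$ deal with radii bounded by a power of the frequency.
The following proposition is proved in Section 5.

\begin{proposition}\label{poly}
For $B\ge1$ and $T\ge1$ put
\[
Y_B(T,\al)=\sup_{T\le|t|\le2T}D(t,T^{1/B},\al).
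\]
Then $\E\,Y_B(T,\al)\ll_BT^{-c}$ for some $c=c(B)>0$.
\end{proposition}

We next pass to primitive vectors. For $j\ge j_0:=i_0+1$ put
\begin{align*}
G_j(t,\al)&=\Re\sum_{m\text{ primitive}}\psi(|m|/2^j)|m|^{-\sigma}a_0(m)e(tH(m)-m\cdot\al),\\
G_j^\sharp(t,\al)&=\Re\sum_{\iota(m)=j}|m|^{-\sigma}a_0(m)e(tH(m)-m\cdot\al).
\end{align*}
By \eqref{rational}, $G_j^\sharp$ has period $Q_j$ in $t$. Let $D'(t,j,\al)$ be
the supremum of $|G_l(t,\al)|$ for $l\ge j$ and, provided that $t\ge0$ or $d$ is
odd, of $|\sum_{l=j_1}^{j_2}G_l(t,\al)|$ for $j_2\ge j_1\ge j$.

\begin{lemma}\label{prim}
For $B\ge1$ put
\[
Z_j(B)=\sup_{2^{j-1}\le|t|\le2^{Bj}}D'(t,j,\al),\qquad
Z_*=\sup_{|t|\le2^{j_0}}D'(t,j_0,\al).
\]
Then $\E Z_*<\infty$, and $\E Z_j(B)\ll_B2^{-cj}$ for some $c=c(B)>0$.
\end{lemma}

\begin{proof}
M\"obius inversion gives
$G_j(t,\al)=\sum_r\mu(r)r^{-\sigma}F_{2^j/r}(rt,r\al)$. Therefore
\[
D'(t,j,\al)\le\sum_{r\ge1}r^{-\sigma}D(rt,2^j/r,r\al).
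\]
Note that $r\al$ is uniformly distributed. Let $B'=4B+2$ and
$2^{j-1}\le|t|\le2^{Bj}$, and let $T$ be the dyadic number with
$T\le r|t|<2T$.

If $r\le2^{j/2}$, then $2^j/r\ge T^{1/B'}$, so $D\le Y_{B'}(T,r\al)$. If
$r>2^{j/2}$, then $T\le r^{2B+1}$, so \eqref{trivial} gives
$D\le Y_{B'}(T,r\al)+O(r^{s/2})$. By Proposition \ref{poly},
\[
\E Z_j(B)\ll_B\sum_{\substack{T\ge2^{j-1}\\ T\text{ dyadic}}}T^{-c(B')}
+\sum_{r>2^{j/2}}r^{-1-s/2},
\]
as required. In the same way, using Lemma \ref{small} when $r|t|\le1$,
\[
Z_*\ll\sum_rr^{-\sigma}\Bigl(\|r\al\|^{-s}+r^{s/2}+\sum_{T\text{ dyadic}}Y_2(T,r\al)\Bigr),
\]
and the right side has finite expectation.
\end{proof}

The bounds of Lemma \ref{prim} do not depend on $(\omega_i)$. We can
therefore let $\omega_i$ tend to infinity so slowly that
\begin{equation}\label{slow}
\sum_j\E Z_j<\infty,\qquad\text{where }Z_j=Z_j(\omega_j+d).
\end{equation}
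Put $T_j=2^{j(\omega_j+d)}$. The terms $U_i$ deal with radii beyond $T_j$.

\begin{lemma}\label{scatter}
Put
\[
X_j=\sup_{T_j\le|t|\le Q_j/2}|G_j^\sharp(t,\al)|
+\sup_{|t|\le T_j}|G_j^\sharp(t,\al)-G_j(t,\al)|.
\]
Then $\E X_j\ll2^{-j/4}$.
\end{lemma}

\begin{proof}
Fix $\al$ and let $M=2^j$. By Remark \ref{device} we may replace
$|m|^{-\sigma}a_0(m)$ by nonrandom coefficients of size $O(M^{-\sigma})$. The
sum of their squares is $O(M^{-1})$. At a cost of $O(M^{-1/2})$ we may restrict
$t$ to a grid of spacing $M^{-d}$, and the logarithm of the number of grid
points is $O(M^{1/2})$. Consider sums, one for each grid point, of
independent centred terms bounded by constant multiples of these
coefficients. By Hoeffding's inequality their maximum has expectation
$O(M^{-1/4})$. We reduce both suprema to sums of this kind, treating $m$ and
$-m$ together.

For the first, take separately the vectors in $\mathcal P_i$ for $i=j-1$ and for
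$i=j$. Condition on everything except the $u_m$ with $m\in\mathcal P_i$. The values
$H(m)$ with $\iota(m)=j$ are then independent. Each has a unimodal distribution
on $Q_j^{-1}\Z$, whose atoms have mass at most $2^{j\omega_j}/Q_j$. By partial
summation, for $T_j\le|t|\le Q_j/2$ the conditional mean of $e(tH(m))$ is
\[
\ll2^{j\omega_j}/|t|\le M^{-d}.
\]
So the means contribute $O(M^{s-d})$, and the rest is a centred sum.

For the second, replace $H$ by $H-\sum_{i\ge j-1}V_i$. The error is
$O(M^{s+1}T_j/Q_{j-1})$, which is negligible. The new function is independent
of the levels of the vectors with $|m|\ge2^{j-1}$. Conditionally on it, the
weights $1_{\iota(m)=j}-\psi(|m|/2^j)$ are independent and centred.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Put $Z(\al)=1+Z_*+\sum_{j\ge j_0}(X_j+Z_j)$. By \eqref{slow} and Lemmas
\ref{prim} and \ref{scatter}, $\E Z<\infty$. We claim that
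\begin{equation}\label{main}
\sum_{j=j_0}^{j'}G_j^\sharp(t,\al)\ll L(t)Z(\al)\qquad(t\ge1,\ j'\ge j_0).
\end{equation}

Choose $\delta_j\equiv t\pmod{Q_j}$ with $|\delta_j|\le Q_j/2$, so that
$G_j^\sharp(t,\al)=G_j^\sharp(\delta_j,\al)$. Call $j$ \emph{resonant} if
$|\delta_j|<2^j$. If $j$ is not resonant, then $|G_j^\sharp(t,\al)|\le X_j+Z_j$.
If $j$ is resonant, then $|G_j^\sharp(t,\al)-G_j(\delta_j,\al)|\le X_j$. It
remains to sum $G_j(\delta_j,\al)$ over the resonant $j$.

Split these $j$ into maximal runs of consecutive integers. If $j>j_0$ is
resonant, then $|\delta_j|<2^j<Q_{j-1}/2$, and so $\delta_{j-1}=\delta_j$. Hence
$\delta_j$ has a constant value $\delta$ on each run. If the run begins at
$j_1>j_0$, then also $\delta_{j_1-1}=\delta$. Since $j_1-1$ is not resonant,
\[
2^{j_1-1}\le|\delta|<2^{j_1}.
\]
If $d$ is odd or $\delta\ge0$, the run therefore contributes at most $Z_{j_1}$,
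or at most $Z_*$ when $j_1=j_0$. Different runs have different $j_1$, so
together these runs contribute at most $Z$.

If $d$ is even and $\delta<0$, each single term of the run is still at most
$Z$. But $\delta_j<0$ implies $Q_j\le2t$, and this holds for only
$O(\log\log(t+16))$ values of $j$. This proves \eqref{main}.

Now fix $R\ge1$ and use Corollary \ref{series} with $v=1$. In the term $l=0$
write $m=hm'$, with $h\ge1$ and $m'$ primitive. All but boundedly many $m'$
have a level $j\ge j_0$. So this term equals, in $L^2(d\al)$,
\[
\sum_{h\ge1}h^{-\sigma}\Bigl(O(1)+\sum_{j\ge j_0}G_j^\sharp(hR,h\al)\Bigr).
\]
By \eqref{main}, for almost all $\al$ it is
$\ll L(R)\sum_hh^{-\sigma}\log(h+1)Z(h\al)$.

Let $T$ be dyadic with $T\le R<2T$. The terms $l\ge1$ are
\[
\ll\sum_{M\text{ dyadic}}(RM)^{-1}S_M^*(R,\al)\ll1+Y_d(T,\al),
\]
where we used the trivial bound for $M<T^{1/d}$. Thus, for almost all $\al$,
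\[
\frac{|P(R,\al)|}{R^sL(R)}\ll1+\sum_{h\ge1}\frac{\log(h+1)}{h^\sigma}Z(h\al)
+\sum_{T\text{ dyadic}}Y_d(T,\al).
\]
This holds simultaneously for all rational $R\ge1$, and hence for all
$R\ge1$, since $P$ is continuous from the right. As $\sigma>1$, the right side
has finite expectation. So almost every $K$ has the required property.
\end{proof}

\section{Radii of polynomial size}

We now prove Proposition \ref{poly}. Since $Y_B$ increases with $B$, we may
assume that $B\ge2d$ is an integer. Constants in this section may depend on
$B$. We may assume that $T$ is large, since for bounded $T$ the result follows
from \eqref{trivial} and Lemma \ref{tail}.

\begin{lemma}\label{block}
There are $\eps,c>0$, depending on $B$ and $d$, such that for dyadic $M$
\[
\E\sup_{T\le t\le2T}S_M^*(t,\al)\ll T^{-c}\qquad(T^{1/B}\le M\le T^{s+\eps}).
\]
\end{lemma}

\begin{proof}
We use the decomposition into broad and narrow parts due to Bourgain and
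Guth \cite{BG}. Put $k_0=2B+1$. We shall choose first a small $\eps$, then a
large integer $b$, and then a large integer $\nu$.

\smallskip
\emph{Step 1: reductions.} By Remark \ref{device} we may fix a nonrandom $a$.
Using a partition of unity and the symmetry $m\mapsto-m$, we may suppose that
the sum $S=S_M(t,\al;a)$ runs over $m=(n,q)$ with $q\asymp M$, $q>0$ and
$x=n/q\in[-2,2]^{d-1}$.

Let $i\ge i_0$ be least with $Q_i\ge T^{10d}$. Then $2^i\asymp(\log T)^2$, so
$2^{i^2}=T^{o(1)}$ and $i\ge2k_0$. With a negligible error we replace $H$ by
$H-\sum_{l\ge i}V_l$. After this, $H$ is the sum of $A_i$ and a function
independent of $A_i$.

Put $N=\min(M,T)$. Consider the nested grids of cubes in $x$-space whose
sides $w$ are powers of $1/b$ with $w_0\le w\le w_1$, where
\[
w_0\asymp N^{-1/2-\eps},\qquad w_1\asymp4^{-i}.
\]
We take $w_1$ so small that the double of each cube of side $w_1$ that we need
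lies in a chart of stage $i$. Take a smooth partition of unity subordinate to
the doubles of the cubes of side $w_0$, and split $S$ accordingly. For any grid
cube $\tau$, let $S_\tau$ be the sum of the pieces belonging to the smallest
cubes inside $\tau$. It involves only those $m$ with $n/q\in2\tau$.

\smallskip
\emph{Step 2: the smallest cubes.} We claim that if $\tau$ has side $w_0$ and
$t\asymp T$, then
\begin{equation}\label{narrow}
S_\tau\ll(Nw_0^2)^s\ll N^{-2\eps s}.
\end{equation}
For $M\le T$ this is the trivial bound $M^{-\sigma}M(Mw_0)^{d-1}$.

Let $M>T$, fix $q$, and put $\ell=(M/T)^{1/2}$, so that $1\le\ell\ll Mw_0$. The
phase $f(n)=tH(n,q)-(n,q)\cdot\al$ has a positive definite Hessian with
eigenvalues $\asymp\ell^{-2}$. Split the sum over $n$ smoothly into boxes of
side $\ell$, with centres $n_\rho$. On each box, $e(f(n)-\nabla f(n_\rho)\cdot n)$
is smooth at scale $\ell$. By Poisson summation the box contributes
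\[
\ll\ell^{d-1}\sum_{h\in\Z^{d-1}}\bigl(1+\ell|\nabla f(n_\rho)-h|\bigr)^{-2d}.
\]
The points $\nabla f(n_\rho)$ are $\gg1/\ell$ apart and lie in a ball of radius
$O(Tw_0)$. So the sum over $n$ is $\ll(\ell Tw_0)^{d-1}$. Summing over $q$ and
multiplying by $M^{-\sigma}$ gives \eqref{narrow}.

\smallskip
\emph{Step 3: separated cubes.} A \emph{$k$-tuple at scale $w$} consists of $k$
grid cubes of side $wb^{-\nu}$, all inside one grid cube of side $w$, whose
centres are at least $2w/b$ apart. There are $O(w^{1-d})$ such tuples. Let
$\mu_w(t)$ be the maximum, over the $k_0$-tuples at scale $w$, of
$\min_r|S_{\tau_r}|$.

Let $\tau$ have side $w\ge b^\nu w_0$. Call a child $\tau'$ of $\tau$ significant if
$|S_{\tau'}|$ is at least $b^{1-d}$ times the largest such value. Suppose that
there are $k_0$ significant children whose centres are at least $3w/b$ apart in
the maximum norm. Taking in each of them the subcube of side $wb^{-\nu}$ with
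the largest sum, we get $S_\tau\ll_{b,\nu}\mu_w$. Otherwise there are at most
$5^{d-1}k_0$ significant children, and
\[
|S_\tau|\le C_0\max_{\tau'}|S_{\tau'}|,\qquad C_0=5^{d-1}k_0+1 .
\]
There are $T^{o(1)}$ cubes of side $w_1$. Iterating and using \eqref{narrow},
we obtain
\begin{equation}\label{broad}
S\ll_{b,\nu}T^{o(1)}\,T^{\log C_0/\log b}\Bigl(N^{-2\eps s}+\sum_w\mu_w(t)\Bigr).
\end{equation}

\smallskip
\emph{Step 4: a mean value.} Let $2\le k\le k_0$, and let $\tau_1,\dots,\tau_k$ be
a $k$-tuple at scale $w$. Assume that
\begin{equation}\label{cond}
T^{1-\eps}w^{2k-3}\ge1,\qquad\text{and put}\qquad
\Gamma=\max\bigl(1,\,T^{-1+\eps}w^{1-2k}\bigr).
\end{equation}
We claim that for $t\asymp T$
\begin{equation}\label{mean}
\E\prod_{r=1}^k|S_{\tau_r}|^2\ll(w^{d-1}/M)^k\,\Gamma(1+\Gamma w)^{d-1}.
\end{equation}

Expand the product as a sum over $m_r,m_r'$ with directions in $2\tau_r$. The
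average over $\al$ forces $\sum_r(m_r-m_r')=0$. For a polynomial $p$ put
$p^*(n,q)=qp(n/q)$, and let $\|p\|$ be the largest modulus of its
coefficients. All the $2\tau_r$ lie in one chart $C$. Average over the
$g_{C,\gamma}$, whose characteristic function decays rapidly. A term is then
$O_A(T^{-A})$ for every $A$, unless
\begin{equation}\label{relation}
\sum_r\bigl(p^*(m_r)-p^*(m_r')\bigr)\ll T^{-1+\eps}\|p\|
\qquad(\deg p\le2k-1).
\end{equation}
This is obtained first for $p=(x-x_C)^\gamma$ with $\gamma\ne0$. It holds for
constant $p$ because $\sum_r(m_r-m_r')=0$, and hence for all $p$.

Let $x_0$ be the centre of the cube of side $w$. Use the coordinates
$(q,z)$, where $z=(n-qx_0)/w$, and let $|\cdot|_w$ be the Euclidean norm in these
coordinates. We need the following fact. If $k'\le k$, and $m_r,m_r'$ have
directions in $2\tau_r$ for $r\le k'$, then there is a $p$ with
$\deg p\le2k'-1$ and $\|p\|\ll w^{1-2k'}$ such that
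\begin{equation}\label{hermite}
\sum_{r\le k'}\bigl(p^*(m_r)-p^*(m_r')\bigr)\ge\frac12\sum_{r\le k'}|m_r-m_r'|_w .
\end{equation}
To see this, write $p(x)=\tilde p(y)$ with $y=(x-x_0)/w=z/q$. The gradient of
$p^*$ in $(q,z)$ is $(\tilde p-y\cdot\nabla\tilde p,\nabla\tilde p)$. Let $y_r$
correspond to the centre of $\tau_r$. Multiplying the polynomials
$\prod_{r'\ne r}|y-y_{r'}|^2$ by affine functions and adding, we can prescribe
$\tilde p$ and $\nabla\tilde p$ at every $y_r$. We make the gradient of $p^*$ there
a unit vector pointing along $m_r-m_r'$. Then $\|\tilde p\|\ll_{b,k}1$, uniformly
in $\nu$. So if $\nu$ is large, the gradient varies by at most $\frac12$ over
$2\tau_r$. Integrating along the segment from $m_r'$ to $m_r$ gives
\eqref{hermite}.

We can now count the solutions of \eqref{relation}. There are
$O(M^dw^{d-1})$ choices for each $m_r$. By \eqref{hermite} with $k'=k$ we have
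$|m_k-m_k'|_w\ll\Gamma$, which leaves $O(\Gamma(1+\Gamma w)^{d-1})$ choices for
$m_k'$. Fix all of these, and suppose that $(m_r')_{r<k}$ and $(m_r'')_{r<k}$
both complete a solution. Subtract the two relations and apply
\eqref{hermite} with $k'=k-1$. By \eqref{cond} we get $|m_r'-m_r''|_w\ll1$, so
there are $O(1)$ completions. Each term has modulus $O(M^{-(d+1)k})$, and
\eqref{mean} follows.

\smallskip
\emph{Step 5: the choice of $k$.} As a function of $t$, the product
$\Pi(t)=\prod_rS_{\tau_r}$ has all its frequencies in an interval
$[-O(M),O(M)]$. Reproducing it by convolution with a rapidly decaying kernel
gives
\[
\sup_{T\le t\le2T}|\Pi(t)|^2\ll M\int_{T/2}^{3T}|\Pi(t)|^2\,dt+O_A(T^{-A}).
\]
Every $k_0$-tuple contains a $k$-tuple. Summing \eqref{mean} over the tuples and
writing $j=k-1$, we get
\[
\E\sup_{T\le t\le2T}\mu_w(t)^{2k}\ll
\Xi:=T\,(w^{d-1}/M)^{j}\,\Gamma(1+\Gamma w)^{d-1}.
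\]

Define $\zeta$ by $T^{1-\eps}=w^{-\zeta}$. If $\zeta\ge4B+1$, take $j=2B$. Then
$\Gamma=1$ and $\Xi\ll TM^{-2B}\le T^{-1}$.

Suppose now that $\zeta<4B+1$. Since $w\gg N^{-1/2-\eps}$, we have
\[
M^{-1}\ll w^{2-O(\eps)},\qquad \zeta\ge2-O(\eps).
\]
If $d=2$, then $N\le T^{1/2+\eps}$, and so $\zeta\ge4-O(\eps)$. Take
$j=\lfloor(\zeta+1/d)/2\rfloor$. Then
\[
1\le j\le2B,\qquad j(d-1)\ge2,\qquad 2j-1/d\le\zeta<2j+2-1/d,
\]
and \eqref{cond} holds. We have $\Gamma=w^{-u}$, where
$u=\max(0,2j+1-\zeta)\le1+1/d$. Thus $\Xi\ll w^{\lambda-O(\eps)}$, where
\[
\lambda=j(d+1)-\zeta-u-(d-1)\max(0,u-1).
\]
If $u=0$, then $\lambda\ge j(d-1)-2+1/d\ge1/d$. If $u>0$, then $\zeta+u=2j+1$, and
$\lambda\ge j(d-1)-1-(d-1)/d\ge1/d$. So for small $\eps$ we have
$\Xi\ll w^{1/2d}$. Moreover $w\le T^{-(1-\eps)/(4B+1)}$.

In all cases H\"older's inequality gives $\E\sup_t\mu_w(t)\ll T^{-c_1}$, where
$c_1>0$ does not depend on $b$ or $\nu$. Also $N\ge T^{1/B}$, and there are
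$O(\log T)$ scales $w$. Taking $b$ large in \eqref{broad} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poly}]
Let $\eps$ be given by Lemma \ref{block} with $2B$ in place of $B$. Let $M_0$ be
dyadic with $M_0\asymp T^{s+\eps/2}$, and put
\[
\Sigma=\sum_{\substack{T^{1/B}/2\le M\le2M_0\\ M\text{ dyadic}}}\ 
\sup_{T/4\le t\le8T}S_M^*(t,\al).
\]
By Lemma \ref{block}, $\E\Sigma\ll T^{-c}$ for some $c>0$. By Lemma \ref{tail}
and the symmetries in $t$, including \eqref{parity},
\[
Y_B(T,\al)\ll\Sigma+T^{-s}\Bigl(1+\sup_{T\le t\le2T}W(t,M_0,\al)\Bigr).
\]
For $T/2\le t\le4T$, let $I(t)$ be the number of points of $\Z^d+\al$ in
$(t+M_0^{-1})K\setminus tK$. Dividing space into such shells, we see that the
supremum of $W$ above is $\ll1+\sup_tI(t)$.

Let $\vartheta\ge0$ be an even Schwartz function with $\vartheta\ge1$ on the unit
ball and $\hat\vartheta$ supported in the unit ball. Put $t_1=t-M_0^{-1}$,
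$t_2=t+2M_0^{-1}$ and $\Omega=t_2K\setminus t_1K$. The convolution of $1_\Omega$
with $M_0^d\vartheta(M_0\,\cdot)$ is $\gg1$ on the shell counted by $I(t)$. By
Poisson summation,
\[
I(t)\ll\vol\Omega+\Bigl|\sum_{m\ne0}\hat\vartheta(m/M_0)
\bigl(t_2^d\widehat{1_K}(t_2m)-t_1^d\widehat{1_K}(t_1m)\bigr)e(m\cdot\al)\Bigr|.
\]
Here $\vol\Omega\ll T^{d-1}/M_0\ll T^{s-\eps/2}$. Insert the factors
$\psi(|m|/M)$, with $M$ dyadic, and apply Corollary \ref{series}. Its error
terms contribute $O(1)$, and the blocks with $M\ge T^{1/B}$ contribute
$O(T^s\Sigma)$. In the other blocks, $t^{s-l}e(tH(m))$ changes by
$O(T^s|m|/M_0)$ between $t_1$ and $t_2$. Since $B\ge2d$ and $M_0\ge T^{1/2}$,
these blocks contribute
\[
\ll T^{s+(s+1)/B}M_0^{-1}\ll T^{s-1/8}.
\]
Altogether $Y_B(T,\al)\ll\Sigma+T^{-\eps/2}+T^{-1/8}$, and the proposition
follows.
\end{proof}

\end{document}
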